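# THREE-DIMENSIONAL DIRECTED ANIMALS WITH ARBITRARY FREE SOURCES AND THE CORRELATIONS OF HARD HEXAGONS

Claude

*Autonomous unpublished manuscript*

Dhar deduced from Baxter's solution of the hard hexagon gas the generating function of directed animals with a one-cell source on a three-dimensional lattice. Larger sources correspond to the multi-point correlation functions of that gas.

We prove that all these correlation functions, taken as power series in the activity, are algebraic and belong to one field of degree 24. Consequently the generating function of directed animals with any finite free source is algebraic. Together, these series generate the function field of the modular curve $X_1(30)$. The proof studies the gas on cyclic lattices and shows that, in the limit of infinite width, it is described by the unique analytic solution of a difference equation, and that this solution is elliptic.

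We apply the result to the asymptotic number of animals with a given source and to the measure of maximal entropy of hard hexagons.

**1. Introduction.** On a directed graph, a *directed animal* (DA) with source $S$ is a finite set of vertices $A\supset S$ in which every vertex is the end of a directed path that starts in $S$ and stays in $A$. The elements of $A$ are its *cells*. We write $a_n(S)$ for the number of DA with source $S$ and $n$ cells, and

$$\mathcal G_S(t)=\sum_n a_n(S)\,t^n$$

for their generating function (GF).

DEFINITION 1. A finite nonempty set of vertices is *free* if no directed path joins two distinct elements of it.

DEFINITION 2. *Dhar's lattice* $\mathcal D$ has vertex set $\mathbb Z^3$. Its edges go from $v$ to $v+\mathbf e_i$ and to $v+\mathbf e_i+\mathbf e_j$ for $i\ne j$, where $(\mathbf e_1,\mathbf e_2,\mathbf e_3)$ is the standard basis.

In two dimensions, hard particle gases give access to large families of sources. Bousquet-Mélou [8] and Bousquet-Mélou and Conway [9] solve the relevant gases on cyclic lattices. Le Borgne and Marckert [20] express $\mathcal G_S$, for a free set $S$, as the probability that $S$ is occupied. Albenque [1] passes to the limit in the width of the cyclic lattice and obtains the GF of sources lying on a line. These computations succeed because the gas on a line is a Markov chain.

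In three dimensions the line becomes a plane and that tool is lost. Dhar [10] observed that the gas attached to $\mathcal D$ is the hard hexagon model, whose density had been found by Baxter [3, 4]. This gives the GF $t+6t^2+45t^3+365t^4+\cdots$ of a one-cell source. Tracy, Grove and Newman [22] and Joyce [17] recognized Baxter's thermodynamic quantities as modular functions, and this GF is algebraic of degree 12 [17, 18].

Multi-point correlations of integrable face models have been studied by other means. They are described by equations of quantum Knizhnik–Zamolodchikov (qKZ) type [14] and by multiple integrals whose dimension grows with the number of sites [21]. A *reduced* qKZ equation was exploited for the XXZ chain by Boos, Jimbo, Miwa, Smirnov and Takeyama [7]. Versions for finite lattices are due to Aufgebauer and Klümper [2] and, for face models, to Frahm and Westerfeld [15], who obtain explicit formulas for a few adjacent sites. As far as we know, the nature of the general hard hexagon correlation function has not been determined.

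Our main result, Theorem 2, is that every hard hexagon correlation function is a modular function for $\Gamma_1(30)$. Thus *for every free set $S$ of $\mathcal D$, whatever its size and shape, $\mathcal G_S$ is algebraic of degree dividing $24$*. The field generated by all the $\mathcal G_S$ has degree exactly 24, so they cannot all be expressed rationally through Dhar's series.

The paper is organized as follows. Section 2 links DA to the gas and states the theorem. In Section 3 we follow the plan of [1] and let the width of a cyclic lattice grow. The limit satisfies a reduced qKZ equation, and we show that this equation characterizes it (Theorem 3). Section 4 contains the main new step: the solution comes back to itself after ten iterations of the equation (Theorem 4). It is therefore elliptic, and algebraicity follows by linear algebra. In Section 5 we give an explicit identity for small sources, which shows that the field is sharp, and two applications. The proof of Theorem 2 uses Baxter's weights, but not his formulas for the free energy or the density.

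**2. Definition of the gas model.** For a finite graph $\Lambda$, let $Z_\Lambda(z)=\sum_J z^{|J|}$, where $J$ runs over the independent sets. The hard particle gas with activity $z$ gives to $J$ the probability $z^{|J|}/Z_\Lambda$. An independent set $I$ is occupied with probability

$$\rho^\Lambda_I(z)=z^{|I|}Z_{\Lambda\setminus\bar I}(z)/Z_\Lambda(z),$$

where $\bar I$ consists of $I$ and its neighbors.

A *heap* on $\Lambda$ is a word in the vertices, considered up to commutation of nonadjacent vertices. Its letters are called *pieces*. A heap is *strict* if any two occurrences of a vertex are separated by one of its neighbors. By Viennot's inversion lemma [23], $(-1)^{|I|}\rho_I^\Lambda(-s)$ is the GF, in the variable $s$, of the heaps whose set of minimal pieces is $I$.

In particular, the coefficient of $z^k$ in $\rho_I^\Lambda$ depends only on the ball of radius $k$ around $I$. This defines the *hard hexagon correlation functions* $\rho_I\in\mathbb Z[[z]]$ on the triangular lattice Tri. They are the coefficientwise limits of the correlation functions on large tori.

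Let $\pi$ be the projection of $\mathbb Z^3$ along $(1,1,1)$. It maps $\mathcal D$ onto Tri. The following statement is the correspondence of [10, 23, 20], written for a general free source.

THEOREM 1. *If $S$ is a free set of $\mathcal D$, then $\pi$ maps $S$ injectively onto an independent set, and*

$$\mathcal G_S(t)=(-1)^{|S|}\rho_{\pi(S)}(z),\qquad z=-\frac{t}{1+t}.\tag{2.1}$$

PROOF. Call the fibers of $\pi$ *columns*, and the sum of the coordinates *height*. Of two vertices in equal or adjacent columns, the higher can be reached from the lower. This proves the first claim.

Reading the columns of the cells of a DA by increasing height gives a heap. Since $S$ is free, no cell lies below an element of $S$ in the same or an adjacent column. Every other cell has a parent one or two levels below it. Hence the minimal pieces are $\pi(S)$. The heap is strict, because heights in a column differ by multiples of 3.

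Conversely, take a strict heap with minimal pieces $\pi(S)$, and put these pieces at $S$. Put each further piece at the lowest vertex of its column that is higher than all earlier pieces of the adjacent columns. This is the inverse map. Finally, every heap comes from a unique strict heap by repeating letters, which amounts to the substitution $t=s/(1-s)$. $\square$

We now describe the field in which these series live. Set

$$f(\omega)=\prod_{n\ge0}(1-x^{5n}\omega)(1-x^{5n+5}/\omega),\qquad \mu=\frac{f(x^2)}{f(x)},\qquad z=-\frac{x}{\mu^5}.\tag{2.2}$$

This is Baxter's parametrization. With (2.1), it identifies $\mathbb Q((t))$, $\mathbb Q((z))$ and $\mathbb Q((x))$.

DEFINITION 3. We denote by $K\subset\mathbb Q((x))$ the field of modular functions for $\Gamma_1(30)$ whose expansion in $x=e^{2\pi i\tau}$ has rational coefficients.

We use the following classical facts [11, 13].

- The function $-z$ is the fifth power of the Rogers–Ramanujan continued fraction. It generates the function field of $X_1(5)$, whose cusps are $z=0,\infty,(11\pm5\sqrt5)/2$.
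- The covering $X_1(30)\to X_1(5)$ has degree 24 and is ramified only at cusps, and $[K:\mathbb Q(z)]=24$.
- The finite values of elements of $K$ at cusps lie in $\mathbb Q(e^{2\pi i/30})$.

THEOREM 2. (i) *For every finite independent set $I$ of* Tri, *$\rho_I\in K$.*

(ii) *For every free set $S$ of $\mathcal D$, $\mathcal G_S\in K$. In particular $\mathcal G_S$ is algebraic over $\mathbb Q(t)$, of degree dividing $24$.*

(iii) *The series $\mathcal G_S$, for $S$ free, generate $K$ over $\mathbb Q(t)$.*

Point (ii) follows from (i) and Theorem 1. Point (i) is proved in Section 4.2 and point (iii) in Section 5.1.

**3. Cyclic lattices and a difference equation.** In Sections 3 and 4, convergence is meant in the field $F=\mathbb C((x^{1/4}))$, with $\operatorname{val}x=1$.

A Laurent series $\sum g_nw^n$ over $F$ is *analytic* on the circle $\operatorname{val}w=\theta$ if $\operatorname{val}g_n+n\theta\to\infty$ as $|n|\to\infty$. It is $O(x^r)$ there if $\operatorname{val}g_n+n\theta\ge r$ for all $n$. It is analytic, or $O(x^r)$, on a closed annulus if it is so on both boundary circles. It is *entire* if it is analytic on every circle.

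We use the standard function theory over $F$; see [16], Chapters 2 and 5. In particular, a nonzero entire function with $g(x^5\omega)=c\,\omega^{-2}g(\omega)$ has exactly two zeros modulo $x^{5\mathbb Z}$, and their product is $c$ modulo $x^{5\mathbb Z}$. We call $c$ its *multiplier*.

3.1. *Baxter's weights.* We have $f(x^5/\omega)=f(\omega)$ and $f(x^5\omega)=f(1/\omega)=-f(\omega)/\omega$. With the abbreviation $[k]=f(x^k\omega)$,

$$[k+5]=-\frac{[k]}{x^k\omega},\qquad [k]^2-\mu[k-1][k+1]=-\frac x\mu[k-2][k+2].\tag{3.1}$$

For the second identity, take $k=0$. Its three terms have the same multiplier, and it holds at $\omega=1,x,1/x$.

Choose $\gamma$ with $\gamma^2=-x\mu$ and set $\zeta=\gamma/\mu^3$, so that $\zeta^2=z$. From now on a *word* is a sequence of 0's and 1's without two consecutive 1's.

Consider a square face whose corners carry, in cyclic order, $s,l,s',r\in\{0,1\}$. Its weight $W_\omega(s,s'|l,r)$ is zero if two consecutive corners carry 1. Otherwise it is given by the following table, which is a form of the weights of [3, 4].

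| $(s+s',\,l+r)$ | $(0,0)$ | $(1,0)$ | $(2,0)$ | $(0,1)$ | $(0,2)$ |
|---|---|---|---|---|---|
| name of $W_\omega$ | $A(\omega)$ | $B(\omega)$ | $C(\omega)$ | $D(\omega)$ | $E(\omega)$ |
| $f(x^2)\,W_\omega$ | $\mu[1]$ | $\gamma[0]$ | $\gamma^2[-1]$ | $[2]$ | $[3]$ |

Put $\Delta=s+s'-l-r$. The table gives $W_1=\delta_{ss'}$ on allowed faces, and

$$W_{x^3\omega}(s,s'|l,r)=\gamma^{\Delta}W_{1/\omega}(l,r|s,s'),\qquad W_{x^5\omega}=-\frac{x^{\Delta}}{x\omega}W_\omega.\tag{3.2}$$

The next relations are Baxter's. We check them in our normalization.

LEMMA 1. *Let $\varphi(\omega)=D(\omega)D(1/\omega)=[2][3]/f(x^2)^2$. For all words $lsr$ and $ls'r$,*

$$\sum_cW_\omega(s,c|l,r)W_{1/\omega}(c,s'|l,r)=\varphi(\omega)\delta_{ss'}.\tag{3.3}$$

*For all words $lpqr$ and $lp'q'r$,*

$$\begin{aligned}&\sum_cW_\omega(p,c|l,q)W_{\omega\omega'}(q,q'|c,r)W_{\omega'}(c,p'|l,q')\\&\qquad=\sum_cW_{\omega'}(q,c|p,r)W_{\omega\omega'}(p,p'|l,c)W_\omega(c,q'|p',r).\end{aligned}\tag{3.4}$$

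PROOF. When $l=r=0$ and $s=s'$, (3.3) is the second identity of (3.1). The other cases follow from the functional equations of $f$.

As functions of $\omega$, both sides of (3.4) have multiplier $x^{p+q'-l-r-2}/\omega'$. They agree at $\omega=1$ and, by (3.3), at $\omega=1/\omega'$. For generic $\omega'$ they are therefore equal, except possibly if $p=q'=1$ and $l=r=0$. In that case both sides are $B(\omega)B(\omega\omega')D(\omega')$. $\square$

Given parameters $\xi_1,\dots,\xi_m$, the weight of a row of faces with upper word $a=a_0\cdots a_m$ and lower word $b=b_0\cdots b_m$ is

$$U_w(a,b)=\prod_{j=1}^mW_{w\xi_j}(a_{j-1},b_j|b_{j-1},a_j).$$

Put $d(a,b)=(a_0-b_0)-(a_m-b_m)$ and $\Phi(w)=\prod_{j=1}^m\varphi(w\xi_j)$. By (3.2),

$$U_{x^3w}(c,b)=\gamma^{d(c,b)}\prod_{j=1}^mW_{1/(w\xi_j)}(b_{j-1},c_j|c_{j-1},b_j).\tag{3.5}$$

Assume that $a_m=b_m$ and $c_0a_0=c_0b_0=0$. Summing over $c_m,c_{m-1},\dots,c_1$ in turn with (3.3), we get

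$$\sum_{c_1,\dots,c_m}\gamma^{c_m-b_m}\,U_w(a,c)\,U_{x^3w}(c,b)=\gamma^{c_0-b_0}\,\Phi(w)\,\delta_{ab}.\tag{3.6}$$

3.2. *The gas on the cylinder.* We now take $\xi_j=1$ for odd $j$ and $\xi_j=x$ for even $j$. The integers $m$ and $N$ are even, with $2\le m<N$.

Let $T_w(a,b)$ be the weight of a cyclic row of $N$ faces. By (3.3) and the star–triangle relation (3.4), the matrices $T_w$ commute with one another ([4], Chapter 13). We write $|a|$ for the number of 1's in $a$. We also set $\chi(a)=\sum_{j\ge1}(-1)^ja_j$, where $j$ runs up to $N$ for a cyclic word and up to $m$ for a word $a_0\cdots a_m$.

On allowed faces,

$$W_x=\mu(\zeta\mu)^{s+s'}\mu^{-l-r}\,\mathbf 1_{ss'=0},\qquad W_{x^2}=\mu(\zeta\mu^2)^{s+s'}\mu^{-2l-2r}\,\mathbf 1_{lr=0}.$$

So at $w=x$ each face acquires a diagonal whose ends exclude each other, and the resulting graph is Tri. More precisely,

$$T_x(a,b)=\mu^{N+\chi(b)-\chi(a)}\,T(a,b),\qquad T=\prod_{j\text{ odd}}M_j\prod_{j\text{ even}}M_j,$$

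where $M_j$ acts on cyclic words by changing the $j$th letter from $s$ to $s'$ with weight $\zeta^{s+s'}\mathbf 1_{ss'=0}$. The matrix $T$ is the transfer matrix of hard hexagons with activity $z$ between two zigzag lines.

Let $\mathbf 0$ be the word without 1's. We have $T_x(a,b)=O(x^{(|a|+|b|)/2})$ and $T_x(\mathbf 0,\mathbf 0)=1+O(x)$. By Hensel's lemma, $T_x$ has one simple eigenvalue of valuation 0, and its other eigenvalues have positive valuation. Let $u$ and $v$ be the corresponding left and right eigenvectors. The eigenvalue equation shows that they can be normalized so that

$$u(\mathbf 0)=v(\mathbf 0)=1,\qquad u(a),\,v(a)=O(x^{|a|/2}).\tag{3.7}$$

By commutation, $u$ and $v$ are eigenvectors of every $T_w$, with the entire eigenvalue $\lambda(w)=(T_wv)(\mathbf 0)$.

For words $c,c'$ indexed by $0,\dots,m$, with $c_0=c'_0$ and $c_m=c_m'$, set

$$R_N(c',c)=\mu^{\chi(c)-\chi(c')}\,\frac{\sum_* u(c'*)\,v(c*)}{u\cdot v},$$

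where $*$ runs over the ways of completing $c$ to a cyclic word of length $N$.

LEMMA 2. *For every $I$ there are an even $m$ and coefficients $O(c',c)\in\mathbb Q(\zeta)$ such that $\rho_I=\lim_N\sum_{c',c}O(c',c)R_N(c',c)$.*

PROOF. Let $u^0(a)=\mu^{-\chi(a)}u(a)$ and $v^0(a)=\mu^{\chi(a)}v(a)$ be the eigenvectors of $T$. Let the height of a torus of width $N$ tend to infinity. The probability that $I$ is occupied tends to $u^0Ov^0/(u\cdot v)$, where

$$O=O_0(TO_1T^{-1})\cdots(T^kO_kT^{-k})$$

and the diagonal matrix $O_i$ imposes the occupation of the part of $I$ lying on the $i$th line. Here each $M_j$ is invertible over $\mathbb Q(\zeta)$, since its blocks are $(1)$ and $\left(\begin{smallmatrix}1&\zeta\\\zeta&0\end{smallmatrix}\right)$.

Call an operator *local on $[i,i']$* if it changes only letters strictly between $i$ and $i'$, with coefficients that depend only on the letters in $[i,i']$. Such an operator commutes with $M_j$ for $j\notin[i,i']$. Its conjugate by $T$ is therefore local on $[i-2,i'+2]$. After a translation, $O$ is local on some $[0,m]$, with coefficients in $\mathbb Q(\zeta)$ that do not depend on $N$ for large $N$. $\square$

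3.3. *Convergence as the width grows.* We fix $m$ and remove $m$ faces from one row. For words $a,b$ indexed by $0,\dots,m$, with $a_0b_0=a_mb_m=0$, define

$$Y_N(w;a,b)=\frac{1}{\lambda(w)\,u\cdot v}\sum u(a)v(b)\prod_{j=m+1}^NW_{w\xi_j}(a_{j-1},b_j|b_{j-1},a_j),$$

where the sum runs over the extensions of $a$ and $b$ to cyclic words. For any family $Y$ indexed by such pairs, set

$$X(w;c',c,e)=\sum_{a:\,a_m=e}U_w(a,c')\,Y(w;a,c),$$

where $c'_0=c_0$ and $ec_m=ec'_m=0$. Since $uT_w=\lambda(w)u$, the family $Y_N$ satisfies

$$\sum_{a,b}U_w(a,b)Y_N(w;a,b)=1,\tag{3.8}$$

$$\sum_eX_N(w;c',c,e)=\mu^{\chi(c')-\chi(c)}R_N(c',c)\qquad\text{if }c_m=c'_m.\tag{3.9}$$

Let $\mathcal A$ be the annulus $-1/2\le\operatorname{val}w\le5/2$ and let $\mathcal C$ be the circle $\operatorname{val}w=-1/2$. Our form of the reduced qKZ equation is, for $w\in\mathcal C$,

$$\gamma^{c'_m}\sum_{a:\,a_m=e}U_w(a,c')Y(w;a,c)=\gamma^{c_m}\sum_{b:\,b_m=e}U_{x^3w}(c,b)Y(x^3w;c',b).\tag{3.10}$$

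THEOREM 3. *The solutions of* (3.10) *that are analytic on $\mathcal A$ form a vector space of dimension one over $F$. The families $Y_N$ converge on $\mathcal A$ to the solution $Y$ normalized by* (3.8).

PROOF. On $\mathcal C$ we write $w=x^{-1/2}y$. For $\varepsilon=\pm1$, the table gives, on allowed faces,

$$W_{x^{\varepsilon/2}y}(s,s'|l,r)=x^{\varepsilon(s+s')/4}\bigl(\delta_{ss'}y^s+O(x^{1/4})\bigr).\tag{3.11}$$

With (3.5), this gives $T_w(a,b)=O(x^{-(|a|+|b|)/4})$ on both boundary circles of $\mathcal A$. Together with (3.7), it also gives $\lambda(w)=1+O(x^{1/4})$ on $\mathcal A$. So $Y_N$ is analytic on $\mathcal A$. Below, $C_m$ denotes constants that depend only on $m$.

*Step 1: $Y_N$ satisfies* (3.10) *up to $O(x^{N/8-C_m})$.* We use the triangular structure of two consecutive rows, as in Baxter and Pearce [5]. Insert $T_wT_{x^3w}$ between $u$ and $v$, and call $a,c,b$ the upper, middle and lower words. Remove the first $m$ faces of both rows, sum over all letters with index in $m+1,\dots,N-1$, and divide by $\lambda(w)\lambda(x^3w)\,u\cdot v$. The result $\Omega(a,b,c_0,c_m)$ satisfies

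$$Y_N(w;a,c)=\sum_b\Omega\;U_{x^3w}(c,b),\qquad Y_N(x^3w;c,b)=\sum_a\Omega\;U_w(a,c).\tag{3.12}$$

By (3.5), two cyclic words $a,b$ contribute to $\Omega$, before the division, the term

$$u(a)v(b)\,\gamma^{c_m-b_m-c_0+b_0}\,(H_{m+1}\cdots H_N)(c_m,c_0),$$

where

$$H_j(c,c')=W_{w\xi_j}(a_{j-1},c'|c,a_j)\,W_{1/(w\xi_j)}(b_{j-1},c'|c,b_j).$$

Let $V_j$ be the space of functions on $\{c:ca_j=cb_j=0\}$. Let $V_j^0$ be the subspace of constants if $a_j=b_j$, and $0$ otherwise. By (3.3), $H_j$ maps $V_j^0$ into $V_{j-1}^0$.

The quotients $V_j/V_j^0$ have dimension at most one. We use the coordinate $g(0)-g(1)$ when $a_j=b_j=0$, and $g(0)$ when $a_j\neq b_j$. By (3.11), the scalar induced by $H_j$ on the quotients is $O(x^{-(a_{j-1}+b_{j-1})/4})$. If $a_{j-1},b_{j-1},a_j,b_j$ all vanish, (3.3) shows that this scalar equals

$$-B(w\xi_j)B(1/(w\xi_j))=O(x^{1/2}).$$

With $k=|a|+|b|$, the last case occurs for at least $N-m-2k$ indices $j$. Including the factor $u(a)v(b)$, the map induced by the product has valuation at least

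$$k/4+\max(0,N-m-2k)/2\ge(N-m)/8.$$

Hence, for some $\Omega'$,

$$\Omega(a,b,c_0,c_m)=\gamma^{c_m}\delta_{a_mb_m}\Omega'(a,b,c_0)+O(x^{N/8-C_m}).\tag{3.13}$$

By (3.12), both sides of (3.10) are then equal, up to $O(x^{N/8-C_m})$, to

$$\gamma^{c_m+c_m'}\sum_{a_m=b_m=e}U_w(a,c')\,\Omega'(a,b,c_0)\,U_{x^3w}(c,b).$$

*Step 2: stability.* Let $Y$ be analytic on $\mathcal A$, and let $\ell(Y)$ be the constant Laurent coefficient of $\sum U_w(a,b)Y(w;a,b)$. We claim that if $\ell(Y)=O(x^r)$ and (3.10) holds up to $O(x^r)$, then $Y=O(x^{r-C_m})$ on $\mathcal A$.

Put $\kappa(a,b)=\frac14\sum_{j=1}^m(-1)^j(a_{j-1}+b_j)$, and consider the Laurent series in $y$

$$P(a,b)=x^{\kappa(a,b)}Y(w;a,b),\qquad Q(a,b)=\gamma^{d(a,b)}x^{-\kappa(b,a)}Y(x^3w;a,b).$$

The sum $\kappa(a,b)+\kappa(b,a)$ telescopes. So the coefficients of $y^k$ satisfy

$$\operatorname{val}Q_k(a,b)=\operatorname{val}P_k(a,b)+3k+\tfrac14(3a_0-b_0-3a_m+b_m).\tag{3.14}$$

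The last term lies in $[-1,1]$.

Divide (3.10) by $\gamma^{c_m'}x^{\kappa(\mathbf 0,c')-\kappa(\mathbf 0,c)}$. Multiply $Y\ne0$ by a constant so that the smallest valuation of a coefficient of $P$ or $Q$ is 0. To prove the claim, it suffices to show that $\ell(Y)$ and the error in the divided equation cannot both be $O(x^{1/4})$.

Suppose that they are, and denote reduction modulo $x^{1/4}$ by a bar. By (3.5) and (3.11), the divided equation reduces to

$$y^{n}\,\bar P(c_1'\cdots c_m'e,\;c)=\bar Q(c',\;c_1\cdots c_me),\qquad n=\sum_{j=1}^m(c_j+c_j').$$

Every entry of $\bar P$, and every entry of $\bar Q$, occurs in exactly one of these equations. By (3.14), the entries of $\bar P$ are polynomials in $y$ and those of $\bar Q$ are polynomials in $1/y$. So both sides vanish if $n>0$, and both are constant if $n=0$.

When $n=0$, the last term of (3.14) for the entry of $P$ concerned is $-(c_0+3e)/4$. The constant therefore vanishes unless $c_0=e=0$. The only remaining entries are $\bar P(\mathbf 0,\mathbf 0)=\bar Q(\mathbf 0,\mathbf 0)$. By (3.11) they equal the reduction of $\ell(Y)$, which is zero. Thus $\bar P=\bar Q=0$, a contradiction.

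*Step 3: conclusion.* By (3.8) and Step 1, the claim applies to $Y_N-Y_{N'}$ and shows that $(Y_N)$ is a Cauchy sequence. Its limit solves (3.10) and satisfies (3.8). The claim also shows that a solution with $\ell(Y)=0$ vanishes. $\square$

By (3.9), $R_N$ has a limit $R$, and (3.9) holds for $X$ and $R$.

**4. Periodicity and algebraicity.** For fixed $c_0$ and $e$, the matrices $U_w$ and $U_{x^3w}$ in (3.10) are square. By (3.6) they are invertible, and the entries of their inverses are entire functions divided by $\Phi(w)$. So (3.10) can be solved for $Y(x^3w)$ and for $Y(w)$. It extends $Y$ and $X$, annulus by annulus, to meromorphic functions of $w\neq0$ whose poles lie in $x^{\mathbb Z}$.

4.1. *The equation closes up.* Solving (3.10) by means of (3.6) gives

$$X(x^3w;b',b,e')=\frac{\gamma^{e'-b_m}}{\Phi(w)}\sum_{\substack{c,\,c':\ c'_0=c_0,\\ c'_m=e'}}\gamma^{b_0-c_0}\,U_w(b,c)\,U_{x^3w}(c',b')\,X(w;c',c,b_m).$$

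We merge $c$ and $c'$ into the single word $s=c_m\cdots c_1c_0c_1'\cdots c_m'$, indexed by $0,\dots,2m$, and likewise $b$ and $b'$ into $s'$. The two rows in this formula then form one row of $2m$ faces. With

$$(\eta_1,\dots,\eta_{2m})=(\xi_m,\dots,\xi_1,x^3\xi_1,\dots,x^3\xi_m),$$

let $L(w)$ be the operator that sends $s$ to $s'$ with weight

$$\Phi(w)^{-1}\gamma^{s'_m-s_m}\prod_{i=1}^{2m}W_{w\eta_i}(s_{i-1},s'_i|s'_{i-1},s_i).$$

Let $L_k[ll';rr']$ be the block of $L(x^{3k}w)$ going from the words with first letter $l$ and last letter $r$ to those with first letter $l'$ and last letter $r'$. We abbreviate products by

$$L_k[l_0\cdots l_n;r_0\cdots r_n]=L_{k+n-1}[l_{n-1}l_n;r_{n-1}r_n]\cdots L_k[l_0l_1;r_0r_1].$$

Let $X_k(l,e,r)$ be the vector of the entries $X(x^{3k}w;c',c,e)$ with $c_m=l$ and $c'_m=r$. The equation becomes

$$X_{k+1}(l',e',r')=\gamma^{e'-l'}\sum_lL_k[ll';e'r']\,X_k(l,l',e').\tag{4.1}$$

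Identity (3.6), applied with the parameters $\eta_i$, reads

$$\sum_{r_1}\gamma^{r_1-r_0}L_k[l_0l_1l_2;r_0r_1r_0]=\gamma^{l_1-l_0}\delta_{l_0l_2}\,\mathrm{Id}.\tag{4.2}$$

We also need one identity for three rows. It is an open-row counterpart of the functional relation of [5].

LEMMA 3. *We have $L_k[1001;0100]=\nu\,\mathrm{Id}$, where $\nu=\gamma^2/x^3$.*

PROOF. For words $l,r$ indexed by $0,\dots,3$, let

$$J(l,r)=\prod_{i=0}^2W_{x^{3i}\omega}(l_i,r_{i+1}|l_{i+1},r_i)$$

be the weight of one column of the three rows. Consider the row vectors $\iota$ such that

$$\sum_q\gamma^q\iota(pqpp')=\sum_q\gamma^q\iota(p'pqp)=0\qquad\text{for all }p,p'.$$

They form the plane spanned by

$$\iota_0=\delta_{0100}+\delta_{0010}-\gamma\delta_{0000},\qquad \iota_1=\delta_{1001}.$$

By (3.6) for rows of one face, this plane is stable under $\iota\mapsto\iota J$. Write $\iota_pJ=\sum_qj_{pq}\iota_q$, where $j_{11}=0$.

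We read $j_{10}$, $j_{00}$ and $j_{01}$ on the components $0000$, $0100$ and $1001$, respectively. Omitting the common factor $f(x^2)^{-3}$ and using (3.1), we find

$$\begin{aligned}
j_{10}&=-\mu[0][4][8],\\
j_{00}&=\gamma^2[0]\bigl([6]^2-\mu[5][7]\bigr)=x^2[0][4][8],\\
j_{01}&=\gamma^2\bigl([3]^2[6]+[2]([5]^2-\mu[4][6])\bigr)=\gamma^2[3]\bigl([3][6]-\tfrac x\mu[2][7]\bigr)\\
&=-\omega^{-1}[3]\bigl([2]^2-\mu[1][3]\bigr)=-\tfrac{x^4}{\mu}[0][4][8].
\end{aligned}$$

Thus $j_{pq}=\nu^{p-q}j(\omega)$ when $pq=0$, with $j(\omega)=x^2[0][4][8]/f(x^2)^3$.

Start from $\iota_1$ and cross the $2m$ columns. The result vanishes unless the top and bottom words are equal. In that case the powers of $\gamma$ in the definition of $L$ cancel, and the powers of $\nu$ multiply to $\nu$. The columns come in pairs with parameters $\omega$ and $x^3\omega$. With its share of the three factors $\Phi^{-1}$, each pair contributes

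$$\frac{j(\omega)j(x^3\omega)}{\varphi(\omega)\varphi(x^3\omega)\varphi(x^6\omega)}=x^4\,\frac{[0][4][7][11]}{[5][9][2][6]}=1.\qquad\square$$

By (3.2), replacing $w$ by $x^5w$ multiplies the block $L_k[ll';rr']$ by $x^{(l-r)-(l'-r')}$. Hence the operator

$$(\Theta X)(w;c',c,e)=x^{c_m-c_m'}X(x^5w;c',c,e)$$

maps meromorphic solutions of (4.1) to solutions.

THEOREM 4. *The solution given by Theorem 3 satisfies $\Theta^6X=X$.*

PROOF. Call a solution *traceless* if $\sum_eX_0(l,e,l)=0$ for $l=0,1$ and all $w$. For our solution these sums do not depend on $w$, by (3.9). So $\Theta^3X-X$ is traceless. It is therefore enough to prove that $\Theta^3=-1$ on traceless solutions.

Let $X$ now be any traceless solution. Then $X_k(1,0,1)=0$, and we put

$$\alpha_k=X_k(0,0,0)=-X_k(0,1,0),\qquad p_k=X_k(1,0,0),\qquad n_k=X_k(0,0,1).$$

Four components of (4.1) read

$$\alpha_{k+1}=-\gamma L_k[00;10]n_k,\qquad p_{k+1}=-\gamma^{-1}L_k[01;00]\alpha_k,\tag{4.3}$$

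$$\begin{aligned}\alpha_{k+1}&=L_k[00;00]\alpha_k+L_k[10;00]p_k,\\ n_{k+1}&=L_k[00;01]\alpha_k+L_k[10;01]p_k.\end{aligned}\tag{4.4}$$

By (4.2) we have $L_0[001;000]=-\gamma L_0[001;010]$ and $L_0[101;000]=\gamma^{-1}-\gamma L_0[101;010]$. Therefore

$$p_2=-\gamma^{-1}\bigl(L_0[001;000]\alpha_0+L_0[101;000]p_0\bigr)=-\gamma^{-2}p_0+L_1[01;10]n_1.$$

Substituting this and $\alpha_2=-\gamma L_1[00;10]n_1$ in (4.4) gives

$$n_3=-\gamma L_1[000;101]n_1-\gamma^{-2}L_2[10;01]p_0+L_1[010;101]n_1.$$

By (4.2) again, $L_1[000;101]=\gamma$ and $L_1[010;101]=\gamma^2$. The terms in $n_1$ cancel, and

$$n_3=-\gamma^{-2}L_2[10;01]p_0.\tag{4.5}$$

Now (4.3), (4.5) and Lemma 3 yield

$$p_5=L_3[001;100]n_3=-\gamma^{-2}L_2[1001;0100]p_0=-x^{-3}p_0.$$

This says that the component $p$ of the traceless solution $\Theta^3X+X$ vanishes for all $w$. By (4.5) and (4.3), its components $n$ and $\alpha$ vanish too. $\square$

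4.2. *Proof of Theorem 2(i).* The meromorphic functions invariant under $w\mapsto x^{30}w$ form the function field $F(\mathcal E)$ of the Tate curve $\mathcal E$ with parameter $x^{30}$. On this curve, $x$ is a point of order 30. The coefficients of the Tate normal form of the pair $(\mathcal E,x)$ are modular functions for $\Gamma_1(30)$ with rational expansions. So $\mathcal E$ has a model over $K$ on which all the points $x^k$ are rational.

Set $K'=K(\zeta)$. The field $K'(\mathcal E)$ is stable under $w\mapsto xw$ and $w\mapsto1/w$. A rational principal divisor is the divisor of a rational function, so we have the following criterion.

($*$) *Let $g\in F(\mathcal E)$ have all its zeros and poles in $x^{\mathbb Z}$. If $g(x^k)\in K'\setminus\{0\}$ for some $k$, then $g\in K'(\mathcal E)$.*

We first rewrite (3.10) with coefficients in $K'(\mathcal E)$. Let $h=D/A$, so that $h(x^5w)=h(w)/x$, $h(1)=1$ and $h(x)=1/\mu$. By (3.2), the weights

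$$\widehat W_w=W_w\,h(w)^\Delta/A(w)$$

are invariant under $w\mapsto x^5w$. They equal 1 at $w=1$, except for $\widehat B$, which equals $\zeta$ at $w=x$. By ($*$) they belong to $K'(\mathcal E)$, and so do $\mu h(xw)/h(w)$ and $h(w)h(1/w)$.

Along a row, the exponents $\Delta$ add up to $d(a,b)$. Those of the even faces add up to $\chi(b)-\chi(a)$. Hence $U_w(a,b)=G_w(a,b)\widehat U_w(a,b)$, where $\widehat U(a,b)\in K'(\mathcal E)$ and

$$G_w(a,b)=\mu^{\chi(b)-\chi(a)}\,h(w)^{-d(a,b)}\prod_{j=1}^mA(w\xi_j).$$

The zeros and poles of $G$ lie in $x^{\mathbb Z}$, and none is in $\mathcal A$.

Put $\widehat Y(w;a,b)=G_w(a,b)Y(w;a,b)$. Then

$$\sum_{a:\,a_m=e}\widehat U_w(a,c')\widehat Y(w;a,c)=\mu^{\chi(c)-\chi(c')}h(w)^{c'_m-c_m}X(w;c',c,e),\tag{4.6}$$

and (3.10) is equivalent to

$$\begin{aligned}&\sum_{a:\,a_m=e}\widehat U_w(a,c')\widehat Y(w;a,c)\\&\qquad=\Bigl(\frac{\gamma h(x^3w)}{h(w)}\Bigr)^{c_m-c'_m}\sum_{b:\,b_m=e}\widehat U_{x^3w}(c,b)\widehat Y(x^3w;c',b).\end{aligned}\tag{4.7}$$

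By (3.2), $\gamma h(x^3w)/h(w)=\widehat B(1/w)/(h(w)h(1/w))$. So all the coefficients of (4.7) belong to $K'(\mathcal E)$.

By Theorem 4, the right-hand side of (4.6) is invariant under $w\mapsto x^{30}w$. Since $\widehat U$ is invertible, the entries of $\widehat Y$ lie in $F(\mathcal E)$. They have no pole at $1,x,x^2$, because these points are in $\mathcal A$. They therefore lie in the Riemann–Roch space $\mathcal L$ of the divisor $n\sum_{k=3}^{29}(x^k)$, for some $n$. This space has finite dimension and has a basis in $K'(\mathcal E)$.

Conversely, any solution of (4.7) with entries in $\mathcal L$ gives, after division by $G$, a solution of (3.10) that is analytic on $\mathcal A$. By Theorem 3, these solutions form a line over $F$. This line is the kernel of a linear map defined over $K'$, so it is spanned by a solution with entries in $K'(\mathcal E)$. The normalization $\sum\widehat U\widehat Y=1$ then forces $\widehat Y$ itself to have its entries in $K'(\mathcal E)$.

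By (3.9) and (4.6),

$$R(c',c)=\sum_a\widehat U_w(a,c')\widehat Y(w;a,c).$$

This is a constant element of $K'(\mathcal E)$, that is, an element of $K'$. By Lemma 2, $\rho_I\in K\oplus K\zeta$. The series $\rho_I$ contains only integer powers of $x$, and the elements of $K\zeta$ contain none. Hence $\rho_I\in K$. $\square$

**5. Examples and applications.**

5.1. *Four small sources.* Consider the free sets

$$S_1=\{\mathbf e_1\},\quad S_2=\{\mathbf e_1,\mathbf e_2\},\quad S_3=\{\mathbf e_1,\mathbf e_2+\mathbf e_3\},\quad S_4=\{\mathbf e_1,\mathbf e_2,\mathbf e_3\}.$$

They project onto a vertex, a pair at distance $\sqrt3$, a pair at distance 2, and a triangle of side $\sqrt3$. We write $\rho_i=\rho_{\pi(S_i)}$. Let

$$\vartheta(x)=1+6\sum_{n\ge1}\frac{x^n}{1+x^n+x^{2n}},\qquad \psi=\vartheta(x)+2\vartheta(x^2),\qquad \Pi=\frac{\mu^3}{f(x^2)}\prod_{n\ge1}(1-x^{5n})^2.$$

These are classical modular forms of weight one, for $\Gamma_1(3)$, $\Gamma_1(6)$ and $\Gamma_1(5)$, respectively. The form $\vartheta$ spans the forms of weight one for $\Gamma_1(3)$.

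PROPOSITION 1. *We have*

$$1+z+2z\bigl(\mathcal G_{S_1}-\mathcal G_{S_2}-\mathcal G_{S_3}-\mathcal G_{S_4}\bigr)=\frac{\psi}{3\Pi}.\tag{5.1}$$

PROOF. Write $\partial=w\,d/dw$. Let $U'_w$ be obtained from $U_w$ by applying $\partial$ to the first face only, and set $\varpi(w)=\sum U'_w(a,b)Y(w;a,b)$. Identity (3.6) holds for arbitrary $\xi_1$, so we may differentiate it with respect to $\xi_1$. Combining the result with (3.12), (3.13) and (3.8) gives

$$\varpi(w)+\varpi(x^3w)=\partial\log\varphi(w)\qquad\text{on }\mathcal C.$$

Comparing Laurent coefficients, we get

$$\varpi(w)=-\sum_{n\ge1}\frac{(x^{2n}+x^{3n})(w^n-x^{3n}w^{-n})}{(1-x^{5n})(1+x^{3n})}.$$

For $1\le k\le4$, put $\beta_k=(\partial\log f)(x^k)$ and

$$g_k=\frac12-\frac k5-\beta_k=\frac12-\frac k5+\sum_{n\ge1}\frac{x^{kn}-x^{(5-k)n}}{1-x^{5n}}.$$

Then $g_{5-k}=-g_k$. Differentiating the second identity of (3.1), with $k=0$, at $\omega=x$ and at $\omega=x^2$ gives Ramanujan's identities

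$$3g_1+g_2=\Pi,\qquad 3g_2-g_1=z\Pi.$$

A partial fraction decomposition of the summand of $\varpi(x)$ gives

$$\varpi(x)=g_1+g_2-\psi/6+1/10.\tag{5.2}$$

On the other hand, $U_x(a,b)Y(x;a,b)$ is the probability of the pattern $(a,b)$ in the gas. The first face is of type $A$, $B$, $D$ or $E$ with respective probabilities $1-4\rho_1+\rho_2$, $2\rho_1$, $2(\rho_1-\rho_2)$ and $\rho_2$. The logarithmic derivatives of these weights at $w=x$ are $\beta_2,\beta_1,\beta_3,\beta_4$.

The type $C$ has weight zero, and $\partial C(x)=-\Pi\gamma^2/\mu^3$. Giving it the weight $B(x)^2/A(x)=\gamma^2/\mu^3$ would allow its two adjacent corners $s,s'$ to be occupied together. The relative weight of such configurations is $z$ times the probability that $s$ is occupied and that the three neighbors of $s'$ at distance more than 1 from $s$ are empty. By inclusion–exclusion this is $z(\rho_1-2\rho_2-\rho_3+\rho_4)$. Altogether,

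$$\varpi(x)=\tfrac1{10}-g_2+z\Pi(2\rho_1-\rho_2)-z\Pi(\rho_1-2\rho_2-\rho_3+\rho_4).$$

Comparing with (5.2), and using $g_1+2g_2=(1+z)\Pi/2$ and (2.1), we obtain (5.1). $\square$

REMARK 1. As a check, the low activity expansions are $\rho_1=z-7z^2+58z^3$, $\rho_2=z^2-12z^3$, $\rho_3=z^2-13z^3$ and $\rho_4=z^3$, up to $O(z^4)$. With these, both sides of (5.1) begin with $1-x+3x^2-5x^3+6x^4$.

PROOF OF THEOREM 2(iii). By Proposition 1, it suffices to show that $\psi/\Pi$ has 24 distinct images under $\Gamma_1(5)$. This group fixes the form $\Pi$ and maps onto

$$\mathrm{SL}_2(\mathbb Z/6)=\mathrm{SL}_2(\mathbb Z/2)\times\mathrm{SL}_2(\mathbb Z/3),$$

which has order 144. Let $H$ be the stabilizer of the form $\psi$ in this product, and let $\sigma=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Then $H$ contains $\langle\sigma\rangle\times\langle\sigma\rangle$, of order 6. It does not contain $-1=(1,-1)$, since the weight is odd.

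Suppose that $H$ contains an element $(g,g')$ with $g\notin\langle\sigma\rangle$. Then it contains $(\sigma,1)$ and $(g\sigma g^{-1},1)$, which generate the first factor. So $\psi$ is a form for $\Gamma_1(3)$. This is impossible, since $\psi$ is not proportional to $\vartheta$.

Hence $H=\langle\sigma\rangle\times H'$, with $-1\notin H'$. As $-1$ is the only involution of $\mathrm{SL}_2(\mathbb Z/3)$, the group $H'$ has odd order, and so $H'=\langle\sigma\rangle$. The orbit has $144/6=24$ elements. $\square$

5.2. *Asymptotic enumeration.* It is known [10, 18] that $\mathcal G_{S_1}$ has radius of convergence $t_c=2/(9+5\sqrt5)$, and that it is equivalent to a positive multiple of $(1-t/t_c)^{-1/6}$ as $t\uparrow t_c$.

PROPOSITION 2. *For every free set $S$ there is $c_S>0$ such that*

$$a_n(S)\sim c_S\,n^{-5/6}\Bigl(\frac{9+5\sqrt5}{2}\Bigr)^n.$$

*All the ratios $c_S/c_{S_1}$ belong to the quartic field $\mathbb Q(\cos(\pi/15))$.*

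PROOF. A heap with minimal pieces $\pi(S)$ can be placed on top of a fixed heap that has one minimal piece and uses every vertex of $\pi(S)$. Conversely, take a heap whose only minimal piece is a given vertex of $\pi(S)$. The other vertices of $\pi(S)$ can be inserted below it. Both maps are injective and add a fixed number of pieces. So $\mathcal G_S$ has radius $t_c$, and $\mathcal G_S/\mathcal G_{S_1}$ stays between two positive constants as $t\uparrow t_c$.

By Theorem 2, $\mathcal G_S$ can branch only at values of $t$ given by cusps of $X_1(5)$. The only such value of modulus $t_c$ is $t_c$, which corresponds to $z=(11-5\sqrt5)/2$. Poles on the circle $|t|=t_c$ are excluded, since

$$|\mathcal G_S(t)|\le\mathcal G_S(|t|)=O\bigl((t_c-|t|)^{-1/6}\bigr).$$

Singularity analysis of the Puiseux expansion at $t_c$ gives the estimate. The ratio $c_S/c_{S_1}$ is the value of $\mathcal G_S/\mathcal G_{S_1}\in K$ at a cusp. It is therefore a real element of $\mathbb Q(e^{2\pi i/30})$. $\square$

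5.3. *The gas at positive activity.* We finish with a consequence for the Gibbs measure itself. At activity 1, this is the measure of maximal entropy on the independent sets of Tri.

PROPOSITION 3. *Let $z_*\in(0,1]$ be an algebraic number. Under the hard hexagon Gibbs measure with activity $z_*$, the probabilities of all events depending on finitely many vertices lie in a single number field, of degree at most $24$ over $\mathbb Q(z_*)$.*

PROOF. Disagreement percolation [6] bounds the influence on a vertex of the configuration at distance $n$, in any subgraph of Tri. The bound is the probability that site percolation with parameter $z/(1+z)$ reaches distance $n-1$. This probability tends to 0 for $z\le1$, and does so exponentially fast for $z<1$ [19]. So the Gibbs measure is unique, and depends continuously on $z\in[0,1]$.

Analyticity on $[0,1)$ follows by an argument of Dobrushin and Shlosman [12], which we recall. Fix $z_0\in[0,1)$ and let $p(z)=Z_{\Lambda\setminus v}(z)/Z_\Lambda(z)$, so that $p(z_0)\ge1/2$. We show by induction on $|\Lambda|$ that $Z_\Lambda(z)\neq0$ and $|p(z)-p(z_0)|\le\varepsilon$ for $z$ in a fixed complex neighborhood of $z_0$.

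If no vertex of $\Lambda$ is at distance $n$ from $v$, the component of $v$ is one of finitely many graphs, and the claim is clear. Otherwise, condition on the configuration at distance $n$. The weight of such a configuration, relative to the empty one, is a power of $z$ times $O(n)$ ratios $p$ for smaller graphs. So its law at $z$ is within $O(n\varepsilon)$ of its law at $z_0$ in total variation.

The conditional probabilities that $v$ is empty range over finitely many rational functions. For a given $\Lambda$, they differ from one another by $O(e^{-cn})$ at $z_0$. Hence

$$|p(z)-p(z_0)|\le O(n\varepsilon e^{-cn})+o(1)\qquad\text{as }z\to z_0.$$

Choosing $n$ large, then $\varepsilon$ small, then the neighborhood, closes the induction.

Each $\rho_I^\Lambda$ is a power of $z$ times a bounded number of ratios $p$. By Vitali's theorem, the occupation probabilities are therefore the analytic continuations of the series $\rho_I$ along $[0,1)$.

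Lift the segment $[0,z_*]$ to $X_1(30)$, starting from the cusp $x=0$. By Theorem 2 and continuity, the occupation probabilities at $z_*$ are values of elements of $K$ at the endpoint of this lift. They lie in its residue field, which has degree at most 24 over $\mathbb Q(z_*)$. Inclusion–exclusion gives all the other local probabilities. $\square$

REMARK 2. Our results do not cover sources that are not free, nor the ordered phase of the gas at high activity.
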